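\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[linesnumbered,boxruled,vlined]{algorithm2e}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\dist}{\mathsf{dist}}
\newcommand{\tail}{\mathsf{tail}}
\newcommand{\head}{\mathsf{head}}
\newcommand{\pre}{\mathsf{pre}}
\newcommand{\Ram}{\mathsf{Ram}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\problem}[1]{\begin{center}\fbox{\parbox{0.95\linewidth}{#1}}\end{center}}

\title{Directed Multi-Failure Replacement Paths with an Exponent\\
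Independent of the Number of Failures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \emph{$f$-fault replacement paths ($f$-FRP)} problem asks for the $s$-$t$ distance in a graph after the deletion of any $f$ edges.
For directed real-weighted graphs, Harada and Terao solve it in $O(n^f)$ time when $f\ge4$, which matches the worst-case output size.
They do so by building an oracle with constant query time, at cost $O(n^f)$ for one pair of vertices and $O(n^{f+2})$ for all pairs.

We show that the exponent need not grow with $f$.
For all fixed $f$ and $\eps>0$, we construct deterministically, in $O(n^{6+\eps})$ time, an oracle of size $O(n^{4+\eps})$ that returns the exact distance between any two vertices under any $f$ failures in constant time.
As a consequence, $f$-FRP and its single-source and all-pairs variants can be solved in $O(n^{6+\eps}+K)$ time, where $K$ is the size of the output on the given instance.
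The construction rests on a restoration lemma for directed graphs: one can store $O(n^\eps)$ paths per pair of vertices so that every replacement path is a concatenation of $O(1)$ stored paths.
\end{abstract}

\section{Introduction}\label{sec:intro}

How distances change when a few edges of a network fail is a basic question of fault-tolerant routing.
We consider it for exact distances in a directed graph $G=(V,E,w)$ with $n$ vertices, real weights and no negative cycle.
Vassilevska Williams, Woldeghebriel, and Xu~\cite{VWX22} began the study of the following problem for $f\ge 2$.

\problem{\textbf{$f$-Fault Replacement Paths ($f$-FRP)}

\textbf{Input:} A graph $G$ and vertices $s,t$.

\textbf{Output:} The values $\dist_{G\setminus F}(s,t)$ for $F\subseteq E$ with $|F|\le f$.}

The single-source variant ($f$-FSSRP) asks for all $t$, and the all-pairs variant ($f$-FAPRP) for all $s$ and $t$.
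As usual, the answers for a pair $(s,t)$ are written in a \emph{failure tree}.
Its root is $F=\emptyset$, and each node $F$ carries $\dist_{G\setminus F}(s,t)$.
If $|F|<f$ and this distance is finite, the node has a child $F\cup\{e\}$ for each edge $e$ of one shortest $s$-$t$ path in $G\setminus F$.
The \emph{output size} $K$ is the total number of nodes.
For the three variants it is $O(n^f)$, $O(n^{f+1})$ and $O(n^{f+2})$.

The algorithm of~\cite{VWX22} solves $f$-FRP in $\tilde O(n^{f+1})$ time.\footnote{$\tilde O$ omits factors polylogarithmic in $n$.}
Chi, Duan, Wang, and Xie~\cite{CDWX25} obtained $\tilde O(n^f)$ time for undirected graphs and $f\ge3$.
Harada and Terao~\cite{HT26} then solved $f$-FRP, $(f-1)$-FSSRP and $(f-2)$-FAPRP in directed graphs in $O(n^f)$ time for every $f\ge4$.
Their algorithm first builds a data structure of the following kind and then queries it.

\problem{\textbf{$f$-Fault Distance Sensitivity Oracle ($f$-DSO)}

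\textbf{Preprocess:} A graph $G$.

\textbf{Query:} Given $s,t\in V$ and $F\subseteq E$ with $|F|\le f$, return $\dist_{G\setminus F}(s,t)$.}

The bound of~\cite{HT26} cannot be lowered on instances with $K=\Theta(n^f)$, but only because the answers have to be written down.
This leaves two questions.
Must one spend $n^f$ time on instances with a smaller output?
Must an oracle, which writes nothing in advance, pay an exponent that grows with $f$?

For directed graphs, oracles of size $\tilde O(n^2)$ with constant or logarithmic query time are known for one failure~\cite{DTCR08,BK09} and for two failures~\cite{DP09}.
For more failures, the oracles of Weimann and Yuster~\cite{WY13} and of van den Brand and Saranurak~\cite{BS19} are compact, but their query time is polynomial in $n$.
For \emph{undirected} graphs, Duan and Ren~\cite{DR22} gave an $f$-DSO of size $O(n^4)$ with constant query time.
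Dey and Gupta~\cite{DG24} reduced the size to nearly quadratic for integer weights, with polylogarithmic query time.
The oracle of~\cite{DR22} takes $n^{\Omega(f)}$ time to build, and improving this was left open there.
To our knowledge, no $f$-DSO for directed graphs with polylogarithmic query time and size $n^{o(f)}$ was known.

\subsection{Our Results}

Throughout, $f\ge1$ and $\eps>0$ are fixed, and hidden constants depend on both.
All our algorithms are deterministic.
Table~\ref{tab:results} compares the bounds.

\begin{table}[t]
\centering\small
\caption{Exact oracles for a constant number $f\ge4$ of edge failures.
For integer weights, $W$ bounds their absolute value.
The oracle of~\cite{BS19} is randomized and is shown with its fastest query time.
We quote no preprocessing time for~\cite{DG24}.}\label{tab:results}
\medskip
\begin{tabular}{@{}llllll@{}}
\toprule
 & Graphs & Pairs & Preprocessing & Size & Query\\
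\midrule
\cite{DR22} & undirected, real & all & $|E|^{f+O(1)}$ & $O(n^4)$ & $O(1)$\\
\cite{DG24} & undirected, integer & all & --- & $O(n^2\log^2(nW))$ & $\mathrm{polylog}(nW)$\\
\cite{BS19} & directed, integer & all & $\tilde O(Wn^3)$ & $\tilde O(Wn^3)$ & $\tilde O(Wn)$\\
\cite{HT26} & directed, real & one & $O(n^f)$ & $O(n^f)$ & $O(1)$\\
\cite{HT26} & directed, real & all & $O(n^{f+2})$ & $O(n^{f+2})$ & $O(1)$\\
\midrule
\textbf{This paper} & directed, real & all & $O(n^{6+\eps})$ & $O(n^{4+\eps})$ & $O(1)$\\
\bottomrule
\end{tabular}
\end{table}

\begin{theorem}\label{thm:oracle}
Every directed real-weighted graph without negative cycles has an $f$-DSO of size $O(n^{4+\eps})$ with query time $O(1)$.
It can be constructed in $O(n^{6+\eps})$ time.
\end{theorem}

\begin{theorem}\label{thm:frp}
In such graphs, $f$-FRP, $f$-FSSRP and $f$-FAPRP can be solved in $O(n^{6+\eps}+K)$ time, where $K$ is the size of the output produced.
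\end{theorem}

Compared with the all-pairs oracle of~\cite{HT26}, ours is smaller for every $f\ge3$ and is built faster for every $f\ge5$.
For $f\ge7$ it is built faster than even their single-pair oracle.
In that range, Theorem~\ref{thm:frp} contains their worst-case bounds, and it runs in time linear in the output whenever $K\ge n^{6+\eps}$.
Theorem~\ref{thm:oracle} also applies to undirected graphs, and thus answers the question of~\cite{DR22} on preprocessing time (Section~\ref{sec:further}).

The oracle of~\cite{DR22} uses the restoration lemma of Afek, Bremler-Barr, Kaplan, Cohen, and Merritt~\cite{ABKCM02}; see also~\cite{BW23}.
It says that a shortest path in an undirected graph with $f$ failures consists of at most $f+1$ shortest paths of $G$ and at most $f$ single edges.
This fails in directed graphs already for $f=1$.
Take a long path of unit-weight edges and a separate edge $(p,q)$ of weight $0$.
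Join every path vertex to $p$, and $q$ to every path vertex, with weight $1/4$.
The path is shortest once $(p,q)$ fails, although none of its edges is a shortest path of $G$.
Our main structural result is that a slightly larger supply of paths repairs the lemma.

\begin{theorem}[Directed restoration lemma]\label{thm:restore}
One can compute in $O(n^{6+\eps})$ time a set $\cA$ of paths, with $O(n^\eps)$ paths for each pair of endpoints, that has the following property.
For all $F\subseteq E$ with $|F|\le f$ and all $s,t$ with $\dist_{G\setminus F}(s,t)<\infty$, some shortest $s$-$t$ path in $G\setminus F$ is a concatenation of $O(1)$ members of $\cA$.
\end{theorem}

The size of $\cA$ is optimal up to the factor $n^\eps$, as the complete graph with unit weights shows.
We do not claim that the exponents $4$ and $6$ are optimal.
Our constants come from repeated use of Ramsey's theorem and are enormous.
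For small $f$ the algorithms of~\cite{HT26} remain faster.

\section{Preliminaries}\label{sec:prelim}

The graph $G$ is simple and $n\ge2$.
We use a RAM with $\Theta(\log n)$-bit words that can also add, subtract and compare weights in constant time.
All subgraphs have vertex set $V$, and we identify paths and subgraphs with their edge sets.
An edge $e$ goes from $\tail(e)$ to $\head(e)$.
We write $P[u,v]$ for the part of a path $P$ from $u$ to $v$.
The \emph{gap} between two edges of a path is the absolute difference of their positions on it.
A \emph{failure set} is a set of at most $f$ edges.

\paragraph{Parameters.}
Put
\[
L=\lceil 20f^2/\eps\rceil,\qquad
\lambda=\lceil2\log_2n\rceil,\qquad
B=\max\{\lceil n^{1/L}\rceil,\,2\lambda+1\},\qquad
M=B^{f(f+4)}.
\]
Thus $L$ is a constant, $B^L\ge n$ and $B=O(n^{1/L})$.
Each edge $e$ has a distinct $\lambda$-bit identifier $\mathsf{id}(e)<n^2$.

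\paragraph{Unique shortest paths.}
We replace each weight $w(e)$ by the pair $(w(e),1)$, with componentwise addition and lexicographic order, and keep the notation $w$ and $\dist$.
The first component of a distance is the original distance.
Every cycle now has positive weight, so a walk of minimum weight is a path.
We break the remaining ties by a third component $2^{\mathsf{id}(e)}$, and write $\prec$ for the resulting order on paths.
An operation on such triples takes $O(n^2)$ time, and we charge for this whenever we use $\prec$.

Let $\pi_H(u,v)$ be the unique $\prec$-smallest $u$-$v$ path in a subgraph $H$, if $v$ is reachable from $u$.
Each subpath of it is again of the form $\pi_H(\cdot,\cdot)$.
We often use the following consequence of uniqueness:
\begin{equation}\label{eq:unique}
\text{if }\pi_H(u,v)\subseteq H'\text{ and }\pi_{H'}(u,v)\subseteq H,\text{ then }\pi_H(u,v)=\pi_{H'}(u,v).
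\end{equation}
From now on, a \emph{replacement path} is a path $\pi_{G\setminus F}(u,v)$ for a failure set $F$.
Subpaths of replacement paths are replacement paths.

The paths $\pi_H(u,\cdot)$ form an out-tree $T^+_H(u)$, and the paths $\pi_H(\cdot,v)$ form an in-tree $T^-_H(v)$.
We compute potentials for $G$ once, as in Johnson's algorithm~\cite{Joh77}.
Dijkstra's algorithm then finds any such tree with $O(n^2)$ operations on triples, that is, in $O(n^4)$ time.

As in~\cite{ST83}, an edge of a rooted tree is \emph{light} if the subtree of the child has at most half as many vertices as the subtree of the parent.
A path between the root and any vertex has at most $\log_2n$ light edges.
Of any two edges that join a vertex to its children, at least one is light.

\paragraph{Three classical theorems.}
\begin{itemize}
\item (Ramsey~\cite{Ram30}.) For all $c,\ell$ there is a number $\Ram(c,\ell)$ such that every $c$-coloring of the pairs of a set of this size has a monochromatic subset of size $\ell$.
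\item (Erd\H{o}s--Szekeres~\cite{ES35}.) A sequence of distinct numbers whose increasing subsequences have length at most $p$, and whose decreasing subsequences have length at most $q$, has length at most $pq$.
\item (Haussler--Welzl~\cite{HW87}.) For all $d$ and $\eta>0$ there is a number $c(d,\eta)$ with the following property.
Given a set system of VC-dimension at most $d$ and a nonempty finite sequence of points, some $c(d,\eta)$ or fewer of these points meet every set that contains at least an $\eta$-fraction of the sequence.
\end{itemize}

\section{Our Algorithm}\label{sec:algo}

We first outline the construction.
Let $Q=\pi_{G\setminus F}(s,t)$.
If we could delete $F$ in advance, $Q$ would be a shortest path, but there are too many sets $F$.
Instead we delete pieces of shortest paths that contain a failed edge and can be named with few bits.
We call such a deletion a \emph{cut}.
For each pair $(u,v)$, only $O(M)$ graphs arise by up to $f$ cuts (Section~\ref{sec:cuts}).

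Now take many vertices on $Q$.
By Ramsey's theorem we may assume that the shortest paths between them all avoid $F$, or all pass through the same failed edge.
In the second case we show that a single cut is available to \emph{every} pair of them, removes that edge, and leaves a long part of $Q$ intact.
After at most $f$ cuts we are in the first case.
This gives the restoration lemma (Section~\ref{sec:restore}).

The query follows the scheme of Duan and Ren~\cite{DR22}.
A table supplies a few edges, one of which lies on $Q$, and we split $Q$ there and recurse.
To make progress, the edge must not be too close to the ends of the current subpath.
We ensure this by protecting both ends with edge sets called \emph{shields} (Section~\ref{sec:shields}).
Duan and Ren fill their table with failure sets that maximize the distance, which is the source of their $n^{\Omega(f)}$ time.
We use iterative reweighting and small nets instead (Section~\ref{sec:hit}).
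Section~\ref{sec:query} puts the parts together.

\subsection{Windows and Cuts}\label{sec:cuts}

Recursively deleting subpaths that contain failures is an idea from the approximate oracles of Chechik, Cohen, Fiat, and Kaplan~\cite{CCFK17}.
What we need in addition is that different pairs of vertices delete \emph{exactly} the same edges.

\paragraph{Anchors.}
We select evenly spread edges of a path by a local rule, namely the ruling-set construction of Awerbuch, Goldberg, Luby, and Plotkin~\cite{AGLP89}.
Let $P$ be a path and let $\gamma\ge1$.
Initially all edges of $P$ are alive.
In step $i=1,\dots,\lambda$, discard each alive edge whose identifier has $i$-th bit $1$ and whose gap to some alive edge with $i$-th bit $0$ is less than $\gamma$.
The survivors are the \emph{$\gamma$-anchors} of $P$.

\begin{lemma}\label{lem:anchor}
Distinct $\gamma$-anchors have gap at least $\gamma$.
Every edge of $P$ has a $\gamma$-anchor within gap $\lambda\gamma$.
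Whether an edge is a $\gamma$-anchor depends only on the part of $P$ within gap $\lambda\gamma$ of it.
\end{lemma}
\begin{proof}
Two edges at gap less than $\gamma$ differ in some bit $i$, so they do not both survive step $i$.
An edge discarded in step $i$ is within gap $\gamma$ of an edge that survives step $i$.
Applying this at most $\lambda$ times leads to an anchor.
Finally, by induction, the status of an edge after step $i$ depends only on the edges within gap $i\gamma$.
\end{proof}

\paragraph{Windows.}
Let $u\ne v$ and $R=\pi_H(u,v)$.
The \emph{milestones} of $R$ are its first edge, its last edge, and those of its edges that are light in $T_H^+(u)$ or in $T_H^-(v)$.
There are at most $2\log_2n+2=O(B)$ of them.

\begin{definition}[Scale and window]
Let $e\in R$, and let $\rho$ be the gap from $e$ to the nearest milestone.
The \emph{scale} $\sigma\in\{0,\dots,L-1\}$ of $e$ on $R$ is $0$ if $\rho<B$.
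Otherwise it is defined by $B^\sigma\le\rho<B^{\sigma+1}$.

If $\sigma=0$, the \emph{window} of $e$ is the edge $e$ itself.
If $\sigma\ge1$, put $\gamma=B^{\sigma-1}$ and let $g$ be the $\gamma$-anchor of $R$ nearest to $e$, the earlier one in case of a tie.
The window of $e$ is then the subpath of $R$ formed by the edges within gap $\lambda\gamma$ of $g$.
\end{definition}

By Lemma~\ref{lem:anchor}, the window of $e$ contains $e$.
The next two lemmas show that a path has few windows, and that paths through a common edge share its window.

\begin{lemma}\label{lem:few}
For fixed $H,u,v$, the edges of $R$ have only $O(B^3)$ distinct windows.
\end{lemma}
\begin{proof}
There are $O(B^2)$ edges of scale $0$.
For $\sigma\ge1$, the window is determined by $\sigma$ and $g$.
The anchor $g$ is within gap $B^{\sigma+1}+\lambda\gamma\le2B^{\sigma+1}$ of a milestone, and anchors are at least $B^{\sigma-1}$ apart.
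So each scale and each milestone account for $O(B^2)$ windows.
\end{proof}

\begin{lemma}\label{lem:same}
Let $X$ be a linearly ordered set of vertices.
Suppose that an edge $e$ lies on $\pi_H(u,v)$ with the same scale $\sigma$ for all $u<v$ in $X$.
Then the window of $e$ is the same for all these pairs.
\end{lemma}
\begin{proof}
This is clear for $\sigma=0$, so let $\sigma\ge1$.
On each of the paths, every milestone has gap at least $B^\sigma$ from $e$.
In particular, each path has at least $B^\sigma$ edges on either side of $e$.

Consider $\pi_H(u,v)$ and $\pi_H(u,v')$.
Both lie in $T^+_H(u)$, so they coincide up to and including $e$.
Suppose that they first differ at gap less than $B^\sigma$ after $e$.
The two differing edges join one vertex of the tree to two of its children, so one of them is light.
It is a milestone of its path at gap less than $B^\sigma$ from $e$, a contradiction.
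Hence the two paths have the same edges at all gaps less than $B^\sigma$ from $e$.
By the same argument in $T^-_H(v)$, so do $\pi_H(u,v)$ and $\pi_H(u',v)$.

Every pair $(u,v)$ is linked to $(\min X,\max X)$ through $(\min X,v)$.
Thus all the paths agree at gaps less than $B^\sigma$ from $e$.
By Lemma~\ref{lem:anchor}, the window depends only on $\sigma$ and the edges within gap $2\lambda B^{\sigma-1}<B^\sigma$ of $e$.
\end{proof}

\paragraph{Cuts.}
A replacement path may itself use edges of a window, so we delete only a part of the window.
Number the edges of a window $0,1,2,\dots$ in order, and write these numbers in base $B$ with digit places $0,\dots,L-1$.

\begin{definition}[Cut]
Let $e\in\pi_H(u,v)$, and let $\Lambda$ be a set of at most $f+1$ digit places.
The \emph{cut} of $H$ for the pair $(u,v)$ at $(e,\Lambda)$ deletes those edges of the window of $e$ whose number agrees with the number of $e$ at every place in $\Lambda$.
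In particular, it deletes $e$.

Let $\cH(u,v)$ be the set of graphs obtained from $G$ by at most $f$ successive cuts for $(u,v)$.
For a failure set $F$, let $\cH(u,v;F)$ be the subset obtained when every cut is made at an edge $e\in F$.
Both sets contain $G$, and for $u=v$ they contain nothing else.
\end{definition}

\begin{lemma}\label{lem:family}
We have $|\cH(u,v)|=O(M)$ and $|\cH(u,v;F)|=O(1)$.
In $O(n^6M)$ time we can compute $T^+_H(u)$ and $T^-_H(v)$ for all $u,v$ and all $H\in\cH(u,v)$.
With $O(n^3M)$ words of storage, pointers to the members of $\cH(u,v;F)$ and their trees can then be listed in $O(1)$ time.
\end{lemma}
\begin{proof}
A cut of $H$ for $(u,v)$ is determined by a window, the set $\Lambda$, and at most $f+1$ digits.
By Lemma~\ref{lem:few} there are $O(B^{f+4})$ such descriptions.
So the sequences of at most $f$ descriptions form a search tree with $O(M)$ nodes, each representing a graph $H$.

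At each node we compute the two shortest-path trees in $O(n^4)$ time, which dominates the work on anchors and windows.
We store these trees with preorder numbers and subtree sizes.
For each $e\in\pi_H(u,v)$ and each $\Lambda$, we store a pointer to the corresponding child.
This takes $O(n)$ words per node.
Given $F$, the test $e\in\pi_H(u,v)$ takes constant time, and we follow $O(1)$ pointers from each node, to depth at most $f$.
\end{proof}

\subsection{The Restoration Lemma}\label{sec:restore}

In this subsection and the next, fix a failure set $F$ and a path $Q=\pi_{G\setminus F}(s,t)$.
We order the vertices of $Q$ by their position on $Q$.
We first show that a cut can always spare a long part of $Q$.
Put $c_0=3L(f+1)+1$.

\begin{lemma}\label{lem:spare}
Let $Y$ be a nonempty set of vertices of $Q$ with $Q[\min Y,\max Y]\subseteq H$.
Let $e\in F$ lie on $\pi_H(u,v)$.
Then there are $\Lambda$ and $Y'\subseteq Y$ with $|Y'|\ge|Y|/c_0$ such that the cut of $H$ for $(u,v)$ at $(e,\Lambda)$ deletes no edge of $Q[\min Y',\max Y']$.
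\end{lemma}
\begin{proof}
Write $Q'=Q[\min Y,\max Y]$.
Removing $F$ from the window of $e$ leaves at most $f+1$ subpaths, which we call \emph{segments}.
For an edge $g$ of a segment, let $\delta(g)$ be the most significant place at which the numbers of $g$ and $e$ differ.
A segment $S$ lies on one side of $e$, so $\delta$ is monotone along $S$.
Hence $S$ has fewer than $L$ \emph{boundaries}, meaning pairs of adjacent edges with different values of $\delta$.

List the edges of $Q'\cap S$ as $g_1,g_2,\dots$, in their order on $Q'$.
Suppose that $g_i$ precedes $g_{i+1}$ on $S$.
Between $\tail(g_i)$ and $\head(g_{i+1})$, the path $S$ is the $\prec$-smallest path of $H$ and avoids $F$.
Between the same vertices, $Q'$ is the $\prec$-smallest path of $G\setminus F$ and lies in $H$.
By~\eqref{eq:unique} these two subpaths coincide, so $g_i$ and $g_{i+1}$ are adjacent on $S$.

The list therefore crosses a given boundary in the forward direction only by stepping from the first edge of the boundary to the second, which happens at most once.
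Forward and backward crossings alternate, so each boundary is crossed at most three times.
Mark $g_{i+1}$ whenever $\delta(g_i)\ne\delta(g_{i+1})$.
Each mark requires a crossing, so at most $3L(f+1)$ edges are marked over all segments.

Removing the marked edges splits $Q'$ into at most $c_0$ subpaths.
One of them, $Q''$, contains a set $Y'$ of at least $|Y|/c_0$ vertices of $Y$.
For each segment $S$, the edges of $Q''\cap S$ are consecutive in the list and unmarked, so $\delta$ is constant on them.
Let $\Lambda$ be the set of these at most $f+1$ values.
Every edge $g$ of $Q''$ in the window lies in a segment and differs from $e$ at the place $\delta(g)\in\Lambda$.
So it is not deleted.
\end{proof}

The following lemma is the core of the paper.

\begin{lemma}\label{lem:key}
For every $\ell\ge2$ there is a number $\kappa(\ell)$, depending only on $\ell$, $f$ and $L$, with the following property.
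Every set of at least $\kappa(\ell)$ vertices of $Q$ has a subset $X$ of size $\ell$ for which there is a graph $H$ such that
\[
H\in\cH(u,v;F)\quad\text{and}\quad\pi_H(u,v)=Q[u,v]\qquad\text{for all }u<v\text{ in }X.
\]
\end{lemma}
\begin{proof}
Define $\ell_f=\ell$ and $\ell_r=\Ram(fL+1,\,c_0\ell_{r+1})$ for $r=f-1,\dots,0$.
Put $\kappa(\ell)=\ell_0$.
For $r=0,1,\dots$ we maintain a graph $H$ and a subset $X$ of the given vertices, with $|X|\ge\ell_r$, such that:
\begin{enumerate}[label=(\roman*)]
\item for all $u<v$ in $X$, the graph $H$ arises from $G$ by $r$ cuts for $(u,v)$ at edges of $F$;
\item $Q[\min X,\max X]\subseteq H$;
\item at least $r$ edges of $F$ are missing from $H$.
\end{enumerate}
For $r=0$, take $G$ and the whole given set.

By (ii), $\pi_H(u,v)$ exists for all $u<v$ in $X$.
Call the pair $(u,v)$ \emph{blank} if this path avoids $F$.
For a blank pair, (ii) and~\eqref{eq:unique} give $\pi_H(u,v)=Q[u,v]$.
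If $r=f$, then all pairs are blank by (iii), and we are done.

Let $r<f$.
Give all blank pairs one color.
Color every other pair $(u,v)$ by $(e,\sigma)$, where $e$ is the first edge of $F$ on $\pi_H(u,v)$ and $\sigma$ is its scale.
There are at most $fL+1$ colors, so $X$ has a monochromatic subset $Y$ of size $c_0\ell_{r+1}\ge\ell$.
If its pairs are blank, we are done.

Otherwise all its pairs have one color $(e,\sigma)$.
By Lemma~\ref{lem:same}, they all give $e$ the same window.
Thus, for each $\Lambda$, the cut at $(e,\Lambda)$ is the same for all pairs of $Y$.
Take $\Lambda$ and $Y'$ from Lemma~\ref{lem:spare}, and let $H'$ be the result of this cut.
Then $|Y'|\ge\ell_{r+1}$, and $H'$ and $Y'$ satisfy (i) and (ii) for $r+1$.
They satisfy (iii) because $e$ belongs to $H$ and not to $H'$.
\end{proof}

An \emph{atom} is a single edge of $G$ or a path $\pi_H(u,v)$ with $u\ne v$ and $H\in\cH(u,v)$.
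Let $\cA$ be the set of atoms, so $|\cA|=O(n^2M)$.
Put $k=2\kappa(2)$.

\begin{corollary}\label{cor:atoms}
Every replacement path is a concatenation of at most $k$ atoms.
\end{corollary}
\begin{proof}
Write $Q$ as a concatenation of as few atoms as possible, with break points $v_0<v_1<\dots<v_r$.
If $r>k$, apply Lemma~\ref{lem:key} with $\ell=2$ to $v_0,v_2,v_4,\dots$.
It gives two of these vertices between which $Q$ is a single atom.
This atom replaces at least two others, a contradiction.
\end{proof}

\subsection{Shields}\label{sec:shields}

Lemma~\ref{lem:key} describes $Q$ \emph{between} known vertices.
For the query we need to cover a part of $Q$ \emph{beyond} the known vertices by a stored edge set that avoids $F$.

\begin{definition}[Shield]
Let $a,x\in V$, let $H\in\cH(a,x)$ and let $\sigma\in\{0,\dots,L-1\}$.
Let $J\subseteq\{0,\dots,B\}$ be given as a union of at most $f$ intervals.
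Write $\pre$ for the preorder numbering of $T^+_H(a)$.
The \emph{left shield at $x$} with these parameters is the union of the tree paths from $a$ to the vertices numbered
\[
\pre(x)+jB^\sigma,\qquad j\in\{0,\dots,B\}\setminus J .
\]
Numbers that do not occur are ignored, and the shield is empty if $x$ is not in the tree.
\emph{Right shields at $y$} are defined in the same way from $H\in\cH(y,a)$, the in-tree $T^-_H(a)$ and the number $\pre(y)$.
\end{definition}

There are $O(n^2MB^{2f})$ parameter choices for shields.

Each edge of $F$ that belongs to the tree has a subtree below it, and this subtree occupies an interval of preorder numbers.
Let $J(F)$ be the set of those $j$ for which $\pre(x)+jB^\sigma$ lies in one of these intervals.
It is a union of at most $f$ intervals and can be computed in constant time.
Let $\cL(a,x;F)$ consist of the left shields at $x$ with $H\in\cH(a,x;F)$, any $\sigma$, and $J=J(F)$.
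Define $\cR(y,a;F)$ likewise for right shields.
These families are nonempty, they can be listed in $O(1)$ time, and \emph{all their members are disjoint from $F$}.

\begin{lemma}\label{lem:shield}
There is a constant $h$, depending only on $f$ and $L$, such that the following hold.
\begin{enumerate}[label=(\alph*)]
\item For any vertices $x_1<\dots<x_h$ of $Q$, there are $i<j<h$ such that some member of $\cL(x_i,x_j;F)$ contains $Q[x_j,x_{j+1}]$.
\item For any vertices $y_1>\dots>y_h$ of $Q$, there are $i<j<h$ such that some member of $\cR(y_j,y_i;F)$ contains $Q[y_{j+1},y_j]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $h=\kappa(1+\Ram(L,f+3))$.
For (a), take $X$ and $H$ from Lemma~\ref{lem:key}, and let $a=\min X$.
The path $Q[a,\max X]$ descends from the root of $T^+_H(a)$, so $\pre$ increases along it.
Color each pair $u<v$ of $X\setminus\{a\}$ by $\lfloor\log_B(\pre(v)-\pre(u))\rfloor\in\{0,\dots,L-1\}$.
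We obtain vertices $z_0<z_1<\dots<z_{f+2}$ whose pairs all have one color $\sigma$.

Consider the $f+1$ disjoint intervals $I_r=[\pre(z_r),\pre(z_{r+1}))$ for $r=1,\dots,f+1$.
Each contains at least $B^\sigma$ integers and lies in $[\pre(z_0),\pre(z_0)+B^{\sigma+1})$.
So each contains a number $\pre(z_0)+pB^\sigma$ with $0\le p\le B$.
All vertices numbered in $I_r$ lie in the subtree of $z_r$, and hence in the subtree of $z_1$.

The tree paths to $z_1,\dots,z_{f+2}$ are subpaths of $Q$ and avoid $F$.
Thus the subtree below a failed edge contains none of these vertices, and its interval meets at most one $I_r$.
Some $I_r$ therefore meets no such interval.
Since $H\in\cH(a,z_0;F)$, the member of $\cL(a,z_0;F)$ given by $H$ and $\sigma$ contains the tree path to a vertex numbered in this $I_r$.
Hence it contains $Q[a,z_1]$.
Write $a=x_i$ and $z_0=x_j$.
Then $i<j<h$ and $x_{j+1}\le z_1$, which proves (a).

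For (b), take $a=\max X$ and argue in the same way in $T^-_H(a)$, with the order of $Q$ reversed.
\end{proof}

\subsection{Computing Small Hitting Sets}\label{sec:hit}

We now compute the entries of our table.
The goal is the following lemma, in which $C$ will be the union of two shields.

\begin{lemma}\label{lem:hit}
After a preparation that takes $\tilde O(n^6M^2)$ time, the following can be done in $\tilde O(n^2M)$ time.
Given $x,y\in V$ and $C\subseteq E$, compute a value $\tau$, possibly $\infty$, and a set $N\subseteq E\setminus C$ of size $O(1)$, such that for every failure set $F\subseteq E\setminus C$:
\begin{enumerate}[label=(\alph*)]
\item $\dist_{G\setminus F}(x,y)\le\tau$;
\item if $\dist_{G\setminus F}(x,y)<\tau$, then $\pi_{G\setminus F}(x,y)$ contains an edge of $N$.
\end{enumerate}
\end{lemma}

\paragraph{Pruning the atoms.}
The preparation discards some atoms that cannot be replacement paths.
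Say that an atom $A'$ \emph{beats an atom $A$ $r$ times} if there are vertices
$p_1<q_1\le p_2<q_2\le\dots\le p_r<q_r$,
in this order on both atoms, with $A'[p_i,q_i]\prec A[p_i,q_i]$ for all $i$.
We apply two rules.
\begin{enumerate}
\item Discard every atom that some atom of $\cA$ beats $f+1$ times.
\item Scan the remaining atoms by increasing number of edges.
Keep all single edges.
Keep a longer atom only if it is a concatenation of at most $2k$ kept atoms with fewer edges, and record one such decomposition.
\end{enumerate}
Let $\cK$ be the set of kept atoms.

\begin{lemma}\label{lem:prune}
The set $\cK$ can be computed in $\tilde O(n^6M^2)$ time and has the following properties.
\begin{enumerate}[label=(\alph*)]
\item Every replacement path is a concatenation of at most $k$ members of $\cK$.
\item As a system of edge sets, $\cK$ has VC-dimension $O(f^3)$.
\item Given numbers $z(g)$ on the edges, all sums $z(A)=\sum_{g\in A}z(g)$ for $A\in\cK$ can be computed with $O(n^2M)$ additions.
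Given numbers $q(A)$ on $\cK$, the same holds for all sums $\sum_{A\ni g}q(A)$ for $g\in E$.
\end{enumerate}
\end{lemma}
\begin{proof}
Sort the $O(n^4M)$ nonempty subpaths of atoms by $\prec$, in $\tilde O(n^6M)$ time.
Their ranks allow us to compare two of them, or test them for equality, in constant time.
For two atoms, a dynamic program over their common vertices finds in $O(n^2)$ time how often one beats the other.
A dynamic program over the subpaths of an atom checks Rule~2 in $O(n^2)$ time.
This gives the time bound.

(a) By Corollary~\ref{cor:atoms}, it suffices to show that every atom $A$ that is a replacement path is kept.
Let $A$ be $\prec$-smallest between its ends in $G\setminus F$.
If $A'$ beats $A$ $r$ times, then each of the $r$ edge-disjoint subpaths $A'[p_i,q_i]$ contains an edge of $F$.
So $r\le f$, and $A$ passes Rule~1.
If $A$ has at least two edges, split it at an inner vertex and apply Corollary~\ref{cor:atoms} to both parts.
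This writes $A$ as a concatenation of at most $2k$ atoms that have fewer edges and are replacement paths.
They are kept by induction, so $A$ passes Rule~2.

(b) Put $b=2f+1$.
Suppose that $r$ edges occur in the same order on $A,A'\in\cK$.
Suppose also that, between every two consecutive ones, one of the two atoms has an edge that the other lacks.
Then the $r-1$ pairs of subpaths between their tails all differ.
Each atom beats the other at most $f$ times, so $r\le b$.

Let $S$ be a shattered set of edges.
Choose $A_0\in\cK$ containing $S$, and order $S$ along $A_0$.
Let $S_1$ consist of every second edge of $S$, and choose $A_1\in\cK$ with $A_1\cap S=S_1$.
By the observation above, at most $b$ edges of $S_1$ occur on $A_1$ in increasing order.
By the Erd\H{o}s--Szekeres theorem, some $S_2\subseteq S_1$ with $|S_2|\ge|S_1|/b$ occurs on $A_1$ in decreasing order.

Let $S_3$ consist of every second edge of $S_2$, and choose $A_2\in\cK$ with $A_2\cap S=S_3$.
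Comparing $A_2$ with $A_0$ shows that at most $b$ edges of $S_3$ occur on $A_2$ in increasing order.
Comparing $A_2$ with $A_1$ shows that at most $b$ occur in decreasing order.
Hence $|S_3|\le b^2$ and $|S|=O(b^3)$.

(c) For the first task, evaluate the recorded decompositions from short atoms to long ones.
For the second, scan from long atoms to short ones, and add the current number of each atom to those of its recorded parts.
Each edge of an atom occurs exactly once in its full expansion, so the edge $g$ ends with $\sum_{A\ni g}q(A)$.
\end{proof}

\paragraph{Reweighting.}
The rest of the proof uses iterative reweighting in the style of Clarkson~\cite{Cla95} and of Br\"onnimann and Goodrich~\cite{BG95}.
Put $\theta=1/(4fk)$.
Given nonnegative \emph{masses} $z$ on the edges, call $A\in\cK$ \emph{heavy} if $z(A)>\theta z(E)$.

\begin{lemma}\label{lem:net}
Given integer masses with $O(\log n)$ bits, we can find in $\tilde O(n^2M)$ time a set of $O(1)$ edges of positive mass that meets every heavy atom.
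\end{lemma}
\begin{proof}
Assume that there is a heavy atom.
Set $q(A)=1$ for heavy atoms and $q(A)=0$ for the others.
Repeat the following $m=\lceil(4/\theta)\ln(|\cK|+1)\rceil$ times.
Choose an edge $g$ of positive mass that maximizes $\sum_{A\ni g}q(A)$, and halve $q(A)$ for all $A\ni g$.

Averaging over $g$ with probabilities $z(g)/z(E)$ shows that the maximum is at least $\theta\sum_Aq(A)$.
So each step multiplies $\sum_Aq(A)$ by at most $1-\theta/2$.
If a heavy atom contains $r$ terms of the chosen sequence, then
\[
2^{-r}\le|\cK|\exp(-\theta m/2)\le\exp(-\theta m/4).
\]
Hence $r\ge\theta m/4$.
By Lemma~\ref{lem:prune}(b) and the Haussler--Welzl theorem, $O(1)$ of the chosen edges meet all heavy atoms.
We find them by trying subsets of the $m=O(\log n)$ chosen edges in order of increasing size.
Only polylogarithmically many subsets are tried.
By Lemma~\ref{lem:prune}(c), each step and each trial takes $O(n^2M)$ time.
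\end{proof}

\begin{algorithm}[t]
\caption{$\textsc{Hit}(x,y,C)$}\label{alg:hit}
$z(g)\gets0$ for $g\in C$, and $z(g)\gets1$ for $g\in E\setminus C$\;
\For{$i=1,\dots,T$, where $T=\lfloor4f\log_2n\rfloor+1$}{
  $z_i\gets z$\;
  $P_i\gets$ a minimum-weight $x$-$y$ walk made of at most $k$ atoms of $\cK$ that are not heavy for $z_i$\;
  $\tau_i\gets w(P_i)$, or $\infty$ if there is no such walk\;
  \lIf{$\tau_i<\infty$}{double $z(g)$ once for each distinct edge $g$ of $P_i$}
}
$i^*\gets$ an index that maximizes $\tau_i$\;
\Return $\tau=\tau_{i^*}$ and the set $N$ given by Lemma~\ref{lem:net} for $z_{i^*}$\;
\end{algorithm}

\begin{proof}[Proof of Lemma~\ref{lem:hit}]
We compute $\cK$ once, and then run Algorithm~\ref{alg:hit}.
The masses have $O(\log n)$ bits.
Each $P_i$ is found by $k$ rounds of Bellman--Ford over the atoms, using $w$ only and breaking ties arbitrarily.
So the running time is $\tilde O(n^2M)$.
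Edges of $C$ keep mass $0$, so $N\cap C=\emptyset$.

(a) We may assume $\tau<\infty$, so that all the walks $P_i$ exist.
We claim that one of them avoids $F$, which implies (a).
The edges of $P_i$ have total mass at most $k\theta z_i(E)=z_i(E)/(4f)$.
Thus the final total mass is at most
\[
n^2\bigl(1+1/(4f)\bigr)^T\le n^2\,2^{T/(2f)}.
\]
If every $P_i$ met $F$, some edge of $F$ would be doubled at least $T/f$ times.
Its initial mass is $1$, because $F\cap C=\emptyset$.
Then $2^{T/f}\le n^22^{T/(2f)}$, which contradicts $T>4f\log_2n$.

(b) Suppose that $\pi_{G\setminus F}(x,y)$ exists and avoids $N$.
It is a concatenation of at most $k$ members of $\cK$ by Lemma~\ref{lem:prune}(a).
These avoid $N$, so none of them is heavy for $z_{i^*}$.
The path was therefore a candidate for $P_{i^*}$, and $\tau\le\dist_{G\setminus F}(x,y)$.
\end{proof}

\subsection{Query Algorithm}\label{sec:query}

The oracle consists of the data of Lemma~\ref{lem:family} and one table.
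For every left shield $C_1$ at a vertex $x$ and every right shield $C_2$ at a vertex $y$, the table stores the output $(\tau,N)$ of $\textsc{Hit}(x,y,C_1\cup C_2)$.
It is an array indexed by the parameters of the two shields.
Algorithm~\ref{alg:query} answers a query, with $h$ as in Lemma~\ref{lem:shield}.

\begin{algorithm}[t]
\caption{$\textsc{Query}(s,t,F)$}\label{alg:query}
$U_0\gets\{s,t\}$, and $\Gamma\gets$ the graph on $\{s,t\}$ with no arcs\;
\For{$i=0,\dots,2h$}{
  $U_{i+1}\gets U_i$\;
  \ForEach{$a,x,y,a'\in U_i$, $C_1\in\cL(a,x;F)$ and $C_2\in\cR(y,a';F)$}{
    read $(\tau,N)$ from the table entry of $(C_1,C_2)$\;
    \lIf{$\tau<\infty$}{add an arc $(x,y)$ of weight $\tau$ to $\Gamma$}
    \ForEach{$g\in N\setminus F$}{
      add $g$ to $\Gamma$ with weight $w(g)$, and add its ends to $U_{i+1}$\;
    }
  }
}
\Return $\dist_\Gamma(s,t)$\;
\end{algorithm}

\begin{lemma}\label{lem:query}
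Algorithm~\ref{alg:query} returns $\dist_{G\setminus F}(s,t)$ in $O(1)$ time.
\end{lemma}
\begin{proof}
There are $O(1)$ rounds, and by induction each reads $O(1)$ entries.
So $\Gamma$ has constant size.

All shields used by the query avoid $F$.
By Lemma~\ref{lem:hit}(a), the weight of every arc of $\Gamma$ is at least the distance between its ends in $G\setminus F$.
Hence $\Gamma$ has no negative cycle, Bellman--Ford computes $\dist_\Gamma(s,t)$ in constant time, and $\dist_\Gamma(s,t)\ge\dist_{G\setminus F}(s,t)$.

For the converse, assume that $Q=\pi_{G\setminus F}(s,t)$ exists.
We define a binary tree whose nodes are pairs $x\le y$ of vertices of $Q$.
A node at depth $i$ will have $x,y\in U_i$.
The root is $(s,t)$, and a node with $x=y$ is a leaf.

Let $(x,y)$ be a node at depth $i\le2h$ with $x<y$.
Among the left shields at $x$ used in round $i$, choose $C_1$ to contain as long a prefix of $Q[x,y]$ as possible.
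Among the right shields at $y$ used in that round, choose $C_2$ to contain as long a suffix as possible.
Let $(\tau,N)$ be their table entry.
If $\tau=w(Q[x,y])$, the node is a leaf, and $\Gamma$ has an arc $(x,y)$ of this weight.
Otherwise, by Lemma~\ref{lem:hit}, $Q[x,y]$ contains an edge $g=(p,q)$ of $N$.
Then $g$ is an arc of $\Gamma$ and $p,q\in U_{i+1}$.
We give the node the children $(x,p)$ and $(q,y)$.
Since $g\notin C_1\cup C_2$, the choice of $C_1$ and $C_2$ implies that for all $a\in U_i$,
\begin{equation}\label{eq:progress}
\begin{gathered}
\text{no member of }\cL(a,x;F)\text{ contains }Q[x,q],\\
\text{no member of }\cR(y,a;F)\text{ contains }Q[p,y].
\end{gathered}
\end{equation}

Follow any path down from the root, and let $x_1<x_2<\cdots$ be the distinct left endpoints on it.
When the left endpoint moves from $x_j$ to $x_{j+1}$ at depth $i$, all of $x_1,\dots,x_j$ belong to $U_i$.
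By~\eqref{eq:progress} and Lemma~\ref{lem:shield}(a), there are fewer than $h$ distinct left endpoints.
Likewise, there are fewer than $h$ distinct right endpoints.
Every step down the tree moves one endpoint, so all nodes have depth less than $2h$.

Thus the construction ends within the rounds of the algorithm.
The arcs of the leaves and the edges $g$ of the inner nodes form an $s$-$t$ walk in $\Gamma$ of weight $w(Q)$.
\end{proof}

\subsection{Proof of Main Theorems}\label{sec:proof}

Recall that $B=O(n^{1/L})$ and $L\ge20f^2/\eps$, so $\tilde O(B^{19f^2})=O(n^\eps)$.

\begin{proof}[Proof of Theorem~\ref{thm:restore}]
Let $\cA$ be the set of atoms.
By Lemma~\ref{lem:family}, it has $O(M)=O(n^\eps)$ paths per pair and is computed in $O(n^6M)$ time.
Corollary~\ref{cor:atoms} gives the decomposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:oracle}]
The table has $O(n^4M^2B^{4f})$ entries of constant size, and the remaining data take $O(n^3M)$ words.
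The total is $O(n^{4+\eps})$.
A shield can be listed in $O(n)$ time.
By Lemmas~\ref{lem:family} and~\ref{lem:hit}, the construction therefore takes time
\[
\tilde O\bigl(n^6M^2+n^4M^2B^{4f}\cdot n^2M\bigr)=\tilde O\bigl(n^6B^{3f^2+16f}\bigr)=O(n^{6+\eps}).
\]
Lemma~\ref{lem:query} gives correctness and the query time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:frp}]
We extend the oracle so that it reports paths.
With each entry that has $\tau<\infty$, store the walks $P_1,\dots,P_T$ of Algorithm~\ref{alg:hit}.
Also store an $n\times n$ array that gives, for each edge, the $T$-bit mask of the walks containing it.
This takes $\tilde O(n^2)$ time per entry, so the preprocessing time is unchanged.

For an entry read by a query, the proof of Lemma~\ref{lem:hit}(a) shows that some $P_i$ avoids $F$.
Its weight is at most $\tau$.
Since $T=O(\log n)$, we find it in constant time by combining the masks of the failed edges and using a lookup table.
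Replace each table arc on a shortest $s$-$t$ path of $\Gamma$ by such a walk.
The result is a walk in $G\setminus F$ of weight at most $\dist_{G\setminus F}(s,t)$.
It is a shortest path, because all cycles have positive weight.
So a shortest path with $r$ edges is reported in $O(r+1)$ time.

Now build the failure tree of each required pair from the root down.
A node needs one distance query.
A node with $|F|<f$ and finite distance also needs a path, whose cost is charged to the node and its children.
The time after preprocessing is $O(K)$.
\end{proof}

\section{Further Results}\label{sec:further}

Standard reductions carry Theorem~\ref{thm:oracle} over to two other settings.

\begin{corollary}
The bounds of Theorem~\ref{thm:oracle} hold when both vertices and edges may fail.
They also hold for undirected graphs with nonnegative real weights.
\end{corollary}
\begin{proof}
Replace an undirected edge by two opposite edges, and use $2f$ in place of $f$.
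For vertex failures, split each vertex $v$ into an edge $(v^{\mathrm{in}},v^{\mathrm{out}})$ of weight $0$, and replace each edge $(u,v)$ by $(u^{\mathrm{out}},v^{\mathrm{in}})$.
The failure of $v$ becomes the failure of its new edge, and we query from $s^{\mathrm{in}}$ to $t^{\mathrm{out}}$.
\end{proof}

The ideal statement would be an $f$-DSO of size $n^{2+o(1)}$ with nearly cubic preprocessing time, and we have not reached it.
Theorem~\ref{thm:restore} shows that $O(n^{2+\eps})$ stored paths suffice to express all answers.
The loss lies in finding the break points, since each of the two shields of a table entry is named by two vertices.
It also remains open whether the query time can be made polynomial in $f$ while the exponent of $n$ stays fixed.

\begin{thebibliography}{ABKCM02}\small

\bibitem[ABKCM02]{ABKCM02}
Y.~Afek, A.~Bremler-Barr, H.~Kaplan, E.~Cohen, and M.~Merritt.
Restoration by path concatenation: fast recovery of MPLS paths.
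\emph{Distributed Computing}, 15(4):273--283, 2002.

\bibitem[AGLP89]{AGLP89}
B.~Awerbuch, A.~V. Goldberg, M.~Luby, and S.~A. Plotkin.
Network decomposition and locality in distributed computation.
In \emph{FOCS}, 1989.

\bibitem[BG95]{BG95}
H.~Br\"onnimann and M.~T. Goodrich.
Almost optimal set covers in finite VC-dimension.
\emph{Discrete \& Computational Geometry}, 14:463--479, 1995.

\bibitem[BK09]{BK09}
A.~Bernstein and D.~R. Karger.
A nearly optimal oracle for avoiding failed vertices and edges.
In \emph{STOC}, 2009.

\bibitem[BS19]{BS19}
J.~van den Brand and T.~Saranurak.
Sensitive distance and reachability oracles for large batch updates.
In \emph{FOCS}, 2019.

\bibitem[BW23]{BW23}
G.~Bodwin and L.~Wang.
Improved shortest path restoration lemmas for multiple edge failures: trade-offs between fault-tolerance and subpaths.
arXiv:2309.07964, 2023.

\bibitem[CCFK17]{CCFK17}
S.~Chechik, S.~Cohen, A.~Fiat, and H.~Kaplan.
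$(1+\eps)$-approximate $f$-sensitive distance oracles.
In \emph{SODA}, 2017.

\bibitem[CDWX25]{CDWX25}
S.~Chi, R.~Duan, B.~Wang, and T.~Xie.
Undirected 3-fault replacement path in nearly cubic time.
In \emph{ICALP}, 2025.

\bibitem[Cla95]{Cla95}
K.~L. Clarkson.
Las Vegas algorithms for linear and integer programming when the dimension is small.
\emph{Journal of the ACM}, 42(2):488--499, 1995.

\bibitem[DG24]{DG24}
D.~Dey and M.~Gupta.
Nearly optimal fault tolerant distance oracle.
In \emph{STOC}, 2024. arXiv:2402.12832.

\bibitem[DP09]{DP09}
R.~Duan and S.~Pettie.
Dual-failure distance and connectivity oracles.
In \emph{SODA}, 2009.

\bibitem[DR22]{DR22}
R.~Duan and H.~Ren.
Maintaining exact distances under multiple edge failures.
In \emph{STOC}, 2022. arXiv:2111.03360.

\bibitem[DTCR08]{DTCR08}
C.~Demetrescu, M.~Thorup, R.~A. Chowdhury, and V.~Ramachandran.
Oracles for distances avoiding a failed node or link.
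\emph{SIAM Journal on Computing}, 37(5):1299--1318, 2008.

\bibitem[ES35]{ES35}
P.~Erd\H{o}s and G.~Szekeres.
A combinatorial problem in geometry.
\emph{Compositio Mathematica}, 2:463--470, 1935.

\bibitem[HT26]{HT26}
K.~Harada \textcircled{r} T.~Terao.
A simple optimal algorithm for directed multi-failure replacement paths.
arXiv:2611.29061, 2026.

\bibitem[HW87]{HW87}
D.~Haussler and E.~Welzl.
$\eps$-nets and simplex range queries.
\emph{Discrete \& Computational Geometry}, 2:127--151, 1987.

\bibitem[Joh77]{Joh77}
D.~B. Johnson.
Efficient algorithms for shortest paths in sparse networks.
\emph{Journal of the ACM}, 24(1):1--13, 1977.

\bibitem[Ram30]{Ram30}
F.~P. Ramsey.
On a problem of formal logic.
\emph{Proceedings of the London Mathematical Society}, 30:264--286, 1930.

\bibitem[ST83]{ST83}
D.~D. Sleator and R.~E. Tarjan.
A data structure for dynamic trees.
\emph{Journal of Computer and System Sciences}, 26(3):362--391, 1983.

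\bibitem[VWX22]{VWX22}
V.~Vassilevska Williams, E.~Woldeghebriel, and Y.~Xu.
Algorithms and lower bounds for replacement paths under multiple edge failures.
In \emph{FOCS}, 2022.

\bibitem[WY13]{WY13}
O.~Weimann and R.~Yuster.
Replacement paths and distance sensitivity oracles via fast matrix multiplication.
\emph{ACM Transactions on Algorithms}, 9(2):14:1--14:13, 2013.

\end{thebibliography}
\end{document}
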